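\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\proofpart}[1]{\par\smallskip\noindent\textbf{#1.}\ }

\title[Robust forms of Thompson's conjecture]
{Robust Forms of Thompson's Conjecture for Finite Simple Groups of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the product of any two regular semisimple conjugacy classes in a finite simple group $S$ of Lie type of large rank, over an arbitrary finite field. It contains every nonidentity element, except in one explicit situation where exactly the transvections are missed. We also prove a corrected form of Shalev's quantitative version of Thompson's conjecture in every classical type. In particular, if $S$ is orthogonal of large rank and $-1\in\Omega$, then every real class of size at least $|S|^{1-\tau}$ has square $S$, where $\tau>0$ is an absolute constant.
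\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Call a conjugacy class $C$ of a finite non-abelian simple group $S$ a \emph{Thompson class} if $C^2=S$. Thompson conjectured that such a class always exists. Ellers and Gordeev \cite{EG} reduced the problem to groups of Lie type over fields with at most $8$ elements. Larsen and Tiep \cite{LT1,LT2} settled all but finitely many of these, and Liao, Wang and Zhang recently treated them all.

\begin{theorem}[{\cite[Theorem 1.2]{LWZ}}]\label{thm:LWZ}
Every finite simple group of Lie type over a field with at most $8$ elements has a Thompson class.
\end{theorem}

These proofs work with specially constructed classes. Shalev \cite[Conjecture 10.3]{Sha} predicted much more: for an absolute constant $\tau>0$, \emph{every} class with $|C|\ge|S|^{1-\tau}$ should satisfy $C^2\supseteq S\setminus\{1\}$. Keller, Lifshitz, Marmor and Sheinfeld \cite{KLMS} proved this for alternating groups. For groups of Lie type it needs correction. Sheinfeld \cite{She} exhibited three obstructions, which come from non-real classes, from transvections (following Uhlig), and from scalars of determinant different from $1$. He proved that for a large class of $\mathrm{PSL}_n(2)$ the set $CC^{-1}$ contains every element that is not a transvection. He obtained a similar result for primary cyclic classes of $\mathrm{PGL}_n(q)$.

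More is known about regular semisimple classes. By Gow's theorem \cite{Gow}, a product of two of them contains all nonidentity semisimple elements. For certain such classes the square contains all elements of sufficiently large support \cite{LTT,LT1}. In $\mathrm{GL}_n$, the theorems of Lev \cite{Lev} and Nielsen \cite{Nie} reach all nonscalar targets when one characteristic polynomial is suitably reducible.

Our aim is to pass from the existence of one Thompson class to a description of which classes are Thompson classes. A group of Lie type of large rank is classical. We write it as $S=G/Z(G)$, where $G$ is $\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$ or an orthogonal group $\Omega_n(q)$ of any type. The \emph{support} $\supp g$ of $g\in G$ is the codimension of its largest eigenspace over the algebraic closure.

\begin{theorem}[Regular semisimple classes]\label{thm:A}
There is a constant $r_0$ with the following property. Let $S=G/Z(G)$ have rank at least $r_0$, over any finite field. Let $C_1,C_2$ be regular semisimple classes of $S$, and let $x\in G$ lift an element of $C_2$. Then
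\[
C_1C_2\supseteq S\setminus\{1\}
\]
unless all of the following hold:
\begin{enumerate}
\item $S$ is linear, unitary or symplectic, and $C_1=C_2^{-1}$;
\item $x$ lies in no proper parabolic subgroup of $G$;
\item $x$ is conjugate to $\mu x$ for every $\mu\in Z(G)$.
\end{enumerate}
If they all hold, then $S\setminus C_1C_2$ is exactly the set of transvections.
\end{theorem}

Put $s_0=3$ if $G$ is symplectic and $q$ is odd, and $s_0=2$ otherwise.

\begin{theorem}[Large classes]\label{thm:B}
For every $\delta>0$ there are $\tau>0$ and $r_0$ with the following property. Let $S=G/Z(G)$ have rank at least $r_0$, over any finite field, and let $C$ be any class of $S$ with $|C|\ge|S|^{1-\tau}$. Then $C^{-1}C$ contains the image of every $g\in G$ such that
\[
\supp g\ge\delta n\qquad\text{or}\qquad \operatorname{rank}(g-1)=\supp g\ge s_0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
There are absolute constants $r_0$ and $\tau>0$ such that the following hold whenever $S$ has rank at least $r_0$.
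\begin{enumerate}
\item A real regular semisimple class is a Thompson class unless it satisfies \textup{(1)--(3)} of Theorem~\ref{thm:A}. In an orthogonal group it is therefore always one. In every type, $S$ has at least $q^{n/2-1}/(3n^2)$ Thompson classes.
\item Suppose that $G$ contains every scalar isometry, and let $C$ be a real class with $|C|\ge|S|^{1-\tau}$. If $S$ is orthogonal, then $C^2=S$. In the other types, $C^2=S$ if and only if $C^2$ contains the elements of support less than $s_0$.
\end{enumerate}
\end{corollary}

The hypothesis in (2) holds for $\mathrm{SL}_n(q)$ with $q-1\mid n$, for $\mathrm{SU}_n(q)$ with $q+1\mid n$, for all symplectic groups, and for $\Omega^\pm_{2m}(q)$ with $q$ even or $q^m\equiv\pm1\pmod4$. Section~\ref{sec:obstructions} shows that $s_0$ cannot be lowered. It also shows that in every other classical group of large rank some large real class has a square that misses elements of support linear in $n$.

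For $q\le8$, these results strengthen Theorem~\ref{thm:LWZ} for all but finitely many groups. They use neither that theorem nor machine computation. Two things are not achieved. We do not compute $r_0$, so we say nothing new in small rank. When $G$ omits a scalar isometry, we classify the Thompson classes among the regular semisimple classes, but not among all large classes.

The proof runs as follows. Known character bounds handle targets of support proportional to $n$. A target of smaller support is written as a product of elements of rank one. Each factor is used to move from one characteristic polynomial to another, as in Levelt's construction of hypergeometric groups (see \cite{BH}). The intermediate elements are chosen to commute with a large torus, and conjugation by that torus puts the factors in the required relative position. A factorization is then carried over to an arbitrary class by embedding finitely many orbit segments isometrically. The final reduction to a direct summand parallels the cancellation step in \cite{She}.

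\section{Preliminaries}

\subsection{Notation}
Let $V$ be an $n$-dimensional space over $K$ with a nondegenerate form, linear in the first variable, such that $(v',v)=\epsilon\overline{(v,v')}$. Here $\epsilon=-1$ in the symplectic case and $\epsilon=1$ otherwise. We have $K=\F_{q^2}$ in the unitary case and $K=\F_q$ in the symplectic and orthogonal cases. In the orthogonal case the form is the polarization of a quadratic form $Q$, so $n$ is even when $q$ is.

We regard $\mathrm{GL}_n(q)$ as the unitary group of $V=\F_q^n\times(\F_q^n)^*$ over $K=\F_q\times\F_q$. The involution exchanges the two coordinates, and $((v,\phi),(v',\phi'))=(\phi'(v),\phi(v'))$. In this case dimension and independence refer to free $K$-modules, and assertions about polynomials and eigenvalues are read in each coordinate. Witt's theorem remains valid: independent tuples with the same Gram matrix are conjugate.

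Let $I=I(V)$ be the full isometry group and $G=G(V)$ the subgroup named in the introduction. The quotient $I/G$ is abelian and is detected by the determinant, spinor norm and Dickson invariant. We write $\sim$ for conjugacy in $I$, and put $x^h=h^{-1}xh$ and $[x,h]=x^{-1}x^h$. Let $f_x$ be the characteristic polynomial of $x$ and $D(x)$ the degree of its minimal polynomial.

We use the following standard facts \cite{Wall,LSe}. An orthogonally indecomposable summand of $x$ has a single Galois orbit of eigenvalues up to $\alpha\mapsto\bar\alpha^{-1}$, and at most two Jordan blocks for each eigenvalue. It is cyclic unless $V$ is symplectic or orthogonal and the eigenvalue is $\pm1$. If $V$ is symplectic and $q$ is odd, a unipotent indecomposable has one block of even size or two blocks of equal odd size.

\subsection{Character sums and Gow's theorem}
We quote four results.
\begin{enumerate}
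\item[(C1)] For each $\alpha>0$ there is $\beta>0$ such that $|\chi(x)|\le\chi(1)^\alpha$ whenever $G\le H\le I$, $\chi\in\Irr(H)$, and $x\in H$ has $|C_H(x)|\le|H|^\beta$ \cite[Theorem 1.3]{GLT}.
\item[(C2)] There is an absolute $\sigma>0$ such that, for large $n$, $|\chi(g)|\le\chi(1)^{1-\sigma\supp(g)/n}$ for all $g\in G$ and $\chi\in\Irr(G)$ \cite[Theorem 5.5]{LT1}.
\item[(C3)] For fixed $\alpha>0$, $\sum_{\chi\in\Irr(G)}\chi(1)^{-\alpha}\to1$ as $n\to\infty$, uniformly in $q$ \cite[Theorem 1.2]{LSh}.
\item[(C4)] In a quasisimple group $\mathrm{Sp}_n(q)$, any product of two regular semisimple classes contains all noncentral semisimple elements (\cite{Gow}, \cite[Lemma 5.1]{GT}).
\end{enumerate}

\begin{lemma}\label{lem:large}
For each $\delta>0$ there are $\gamma>0$ and $n_0$ as follows. Suppose that $n\ge n_0$, that $x,y\in I$ have $xG=yG$, and that $|C_I(x)|,|C_I(y)|\le q^{\gamma n^2}$. Then $(x^{-1})^Gy^G$ contains every $g\in G$ with $\supp g\ge\delta n$.
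\end{lemma}

\begin{proof}
Put $H=\langle G,x\rangle$, so that $x^H=x^G$ and $y^H=y^G$. By Frobenius' formula we need
\[
\sum_{\chi\in\Irr(H)}\chi(x^{-1})\chi(y)\chi(g^{-1})/\chi(1)\ne0.
\]
The linear characters contribute $|H:G|$. Since $x$ generates $H/G$, a character not vanishing at $x$ restricts to some $\theta\in\Irr(G)$, and each $\theta$ arises at most $|H:G|$ times. By (C1) with $\alpha=\sigma\delta/4$ and (C2), the nonlinear characters contribute at most $|H:G|\sum_{\theta\ne1}\theta(1)^{-\sigma\delta/2}$ in absolute value. Now use (C3).
\end{proof}

\subsection{Wall forms}
For $g\in I$ put $U_g=(1-g)V$, and call $\rk g=\dim U_g$ the \emph{rank} of $g$. The \emph{Wall form} on $U_g$ is defined by $\omega_g((1-g)v,u)=(v,u)$. It is nondegenerate, and the pair $(U_g,\omega_g)$ determines $g$. Moreover $g\sim g'$ exactly when their Wall forms are isometric \cite{Wall}.

An element of rank $s$ is conjugate into $I(V_0)$ for any nondegenerate $V_0$ with $\dim V_0\ge4s$. If $1\le s\le n/4$, it acts trivially on a nondegenerate plane, whence $g^I=g^G$.

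Write $g=a*b$ if $g=ab$ and $U_a\cap U_b=0$. Then $U_g=U_a\oplus U_b$, and $\omega_g$ is block triangular with diagonal blocks $\omega_a,\omega_b$. Conversely, if $\omega_g$ is nondegenerate on $U\le U_g$, then $g=a*b$ with $U_a=U$ and $U_b=\{v:\omega_g(U,v)=0\}$. Factors can be reordered by $a*b=b*a^b$.

A pair $(u,c)\in V\times K$ is \emph{admissible} if $c+\epsilon\bar c=(u,u)$ and, in the orthogonal case, $c=Q(u)$. The elements of rank one are the maps
\[
r_{u,c}:v\mapsto v-c^{-1}(v,u)u,
\]
where $(u,c)$ is admissible, $\dim Ku=1$ and $c\in K^\times$. The Wall form of $r_{u,c}$ has $\omega(u,u)=c$.

We call $g\ne1$ \emph{alternating} if $V$ is symplectic or orthogonal and $\omega_g$ is alternating. Alternating elements have even rank, and those of equal rank are conjugate. If $V$ is symplectic and $q$ is odd, they are the involutions. Every other $g\ne1$ has a $*$-factor of rank one, because some $\omega_g(u,u)$ is a unit. (In the linear case this holds since a vector space is not the union of two hyperplanes.) We also need the following classical fact.

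\begin{lemma}\label{lem:triangular}
Let $V$ be symplectic or orthogonal with $q$ odd. If $g\ne1$ is not alternating, then $g=r_1*\dots*r_s$ with all $r_i$ of rank one.
\end{lemma}

\begin{proof}
Write $\omega=\omega_g$, choose $u$ with $c=\omega(u,u)\ne0$, and put $U'=\{v:\omega(u,v)=0\}$. By induction we may assume that $U'\neq0$ and that $\omega$ is alternating on $U'$. Take $0\ne v\in U'$ with $\omega(v,u)=0$. After changing the sign of $v$ if necessary, the functionals $\omega(v,\cdot)$ and $\omega(\cdot,u)$ on $U'$ differ. Choose $v'\in U'$ with $\omega(v,v')\notin\{0,\omega(v',u)\}$, and put $\xi=v'-c^{-1}\omega(v,v')u$. Then $\omega(u+v,u+v)=c$, $\omega(u+v,\xi)=0$ and $\omega(\xi,\xi)\ne0$. So induction applies with $u+v$ in place of $u$.
\end{proof}

\subsection{Regular and standard elements}\label{sec:standard}
In this paper $x\in I$ is called \emph{regular} if $f_x$ is squarefree, except that in the orthogonal case $1$ and $-1$ may be double roots. Regular semisimple elements of $G$ and their scalar multiples are regular. They have the following properties when $n$ is large.
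\begin{enumerate}
\item[(R1)] Regular elements with the same characteristic polynomial and the same coset of $G$ are conjugate in $I$. For odd $q$, the coset condition is needed only if $V$ is orthogonal and both $1$ and $-1$ are eigenvalues.
\item[(R2)] A regular $x$ has $C_I(x)G=I$, unless $V$ is orthogonal and $x$ has no eigenvalue $\pm1$.
\end{enumerate}
For (R1), only the generalized $\pm1$-eigenspaces in the orthogonal case need comment. For odd $q$, $x$ is scalar on each of them. The product of their discriminants is determined by $V$ and $f_x$, and the spinor norm determines the discriminant for $-1$. For even $q$, $x$ acts on the plane in question as $1$ or as a reflection, according to its Dickson invariant. For (R2), a maximal torus of $\mathrm{GL}$, $\mathrm{GU}$ or $\mathrm{SO}$ attains every determinant, respectively spinor norm. A regular orthogonal $x$ with an eigenvalue $\pm1$ also commutes with a reflection.

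Let $F=\F_{q^e}$. Put $E=F\times F$ in the linear case and $E=\F_{q^{2e}}$ otherwise, with $e$ odd in the unitary case. Let the bar denote the involution of $E$ over $F$. Give $E$ the form $\Tr_{E/K}(\theta v\overline{v'})$, where $\theta=1$, except that $\bar\theta=-\theta\ne0$ in the symplectic case with $q$ odd. In the orthogonal case put $Q(v)=\Tr_{F/K}(v\bar v)$, which has minus type.

A \emph{Singer subspace} is a subspace $W\le V$ with an isometry onto such an $E$. The torus $T=\{t\in E:t\bar t=1\}$ acts freely on $W\setminus\{0\}$, and we let it act trivially on $W^\perp$. Put $T_0=T\cap G$. Then $|T:T_0|\le q+1$, so $|T_0|\ge q^{e-2}$.

A \emph{Singer element} is a $z\in T$ with $K[z]=E$. All but $O(q^{e/2})$ elements of $T$ are Singer elements, and at most $2e$ of them share a characteristic polynomial. Hence the number of such polynomials in each coset of $T_0$ tends to infinity with $e$, uniformly in $q$. The same is true of the cosets of the subgroup $T^2$ of squares.

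An element $w=z\oplus w_0$ is \emph{standard} if $z$ is a Singer element on a Singer subspace $W=W_w$ and one of the following holds:
\begin{itemize}
\item $V$ is linear, symplectic, or unitary with $n$ odd, and $W=V$;
\item $V$ is unitary with $n$ even or orthogonal with $n$ odd, and $\dim W^\perp=1$;
\item $V$ is orthogonal with $n$ even, $\dim W^\perp=2$, and $w_0$ is $1$ or a reflection.
\end{itemize}
We call $f_z$ the \emph{Singer factor} of $w$. Standard elements are regular and satisfy $C_I(w)G=I$. For large $n$, every coset of $G$ contains one whose Singer factor is coprime to two given characteristic polynomials.

Finally, $a\in I$ is \emph{transversal} to a Singer subspace $W$ if $U_a\cap W^\perp=0$.

\section{Three lifting lemmas}

\subsection{Perturbations of rank one}
For $x\in I$ and an admissible pair $(u,c)$ put
\[
\Phi_{u,c}(X)=c+\bigl((X-x)^{-1}xu,u\bigr)=c+\sum_{i\ge1}(x^iu,u)X^{-i}.
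\]
This is additive over orthogonal decompositions of $x$. For $r=r_{u,c}$, the determinant formula for a perturbation of rank one gives
\begin{equation}\label{eq:det}
f_{xr}=c^{-1}\Phi_{u,c}\,f_x .
\end{equation}
Suppose that $x=z\oplus x'$, where $z$ is a Singer element on $W$. If $\kappa u\in W^\perp$ with $0\ne\kappa\in K$, then \eqref{eq:det} shows that $f_z\mid\kappa f_{xr}$. Thus
\begin{equation}\label{eq:trans}
r\text{ is transversal to }W\text{ whenever }f_z\text{ is coprime to }f_{xr}.
\end{equation}

Put $\Phi^*(X)=\bar\Phi(X^{-1})$, and call $\Phi$ \emph{skew} if $\Phi+\epsilon\Phi^*=0$. We have $f_x^*=X^{-n}f_x/f_x(0)$ and $\det r_{u,c}=-\epsilon\bar c/c$. Hence $cf_y/f_x$ is skew whenever $\det y=\det(xr_{u,c})$.

\begin{lemma}\label{lem:realize}
Let $\Phi=p/f_x$ be skew, with $\deg p\le n$.
\begin{enumerate}
\item Suppose that $x$ is cyclic and that $p$ vanishes at no multiple root of $f_x$. If $V$ is symplectic or orthogonal, suppose that $f_x(\pm1)\ne0$. If $V$ is orthogonal and $q$ is even, suppose that $\Phi(1)=0$. Then $\Phi=\Phi_{u,c}$ for an admissible pair $(u,c)$.
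\item Suppose that $V$ is orthogonal and $x$ is regular, of even rank if $n$ is even. If $q$ is even, suppose that $(X-1)^2\mid p$. Then the same conclusion holds, with one exception. If $n$ is odd and $p$ does not vanish at the simple eigenvalue $\pm1$ of $x$, it holds for some nonzero scalar multiple of $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be a cyclic vector and $A=K[x]$, with adjoint involution $a\mapsto a^*$. The map $a\mapsto((X-x)^{-1}xav,v)$ is injective. By counting, it maps $A$ onto the proper fractions with denominator $f_x$. So $\Phi=c+((X-x)^{-1}xav,v)$ for unique $c$ and $a$, and
\[
\epsilon\Phi^*=\epsilon\bar c-(a^*v,v)-((X-x)^{-1}xa^*v,v).
\]
Skewness therefore means that $a=a^*$ and $c+\epsilon\bar c=(av,v)$.

Some $\iota\in A$ has $\iota-\iota^*$ invertible: take a scalar in the linear and unitary cases, and $x$ otherwise. Thus $A$ is a quadratic \'etale algebra over its fixed ring $A_0$. In each local factor of $A_0$ every unit is a norm, and in a factor that is a field every element is a norm. The hypothesis on $p$ makes $a$ a unit in the factors that are not fields. Hence $a=bb^*$, and we take $u=bv$.

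It remains to check that $c=Q(u)$ when $V$ is orthogonal and $q$ is even. Writing $u=(1-x)v'$, we find $(xv',u)=Q(u)$. So $0=\Phi(1)=c+Q(u)$.

(2) For $\eta=\pm1$, the generalized $\eta$-eigenspace of $x$ is an eigenspace. It has dimension $0$ or $2$, apart from exactly one line when $n$ is odd. A vector $u$ in it contributes $Q(u)(X+\eta)/(X-\eta)$.

If $q$ is odd, $\Phi$ is an odd function of $(X-\eta)/(X+\eta)$, so its pole at $\eta$ is at most simple. Subtract multiples of the functions $(X+\eta)/(X-\eta)$ to remove these poles. If $q$ is even, subtract the constant $\Phi(1)$, which is zero unless $1$ is an eigenvalue. By (1), the remainder is realized on the orthogonal complement of the $\pm1$-eigenspaces. The subtracted terms are realized because a nondegenerate plane represents every element of $\F_q$. A nonzero term belonging to the line can be realized after rescaling $\Phi$.
\end{proof}

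\begin{lemma}\label{lem:step}
Let $\rk r=1$, let $y$ be regular, and let $xrG=yG$. Assume either that $x$ is regular and $f_x\ne f_y$, or that $V$ is not orthogonal, $x$ is cyclic and $f_x,f_y$ are coprime. In the symplectic case assume $f_x(\pm1)\ne0$. Then $xr'\sim y$ for some $r'\sim r$.
\end{lemma}

\begin{proof}
If $V$ is orthogonal with $n$ even, then $r=r^{-1}$, and we may exchange $x$ and $y$ so that $x$ has even rank. For even $q$ it then follows that $(X-1)^2\mid f_y$.

Write $r=r_{u_0,c}$ and apply Lemma~\ref{lem:realize} to $\Phi=cf_y/f_x$. As $\Phi$ is not constant, the resulting $u$ has $\dim Ku=1$. Then $r'=r_{u,c}\sim r$, and $xr'\sim y$ by \eqref{eq:det} and (R1).

In the exceptional case of Lemma~\ref{lem:realize}(2) we still obtain a reflection $r'$ with $f_{xr'}=f_y$. Now only one of $\pm1$ is an eigenvalue of $y$, so $xr'\sim y$ by (R1). Hence $r'G=rG$, and $r'\sim r$.
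\end{proof}

\subsection{Gluing by a torus}
Let $W=E$ be a Singer subspace. We claim that for a surjective $\F_q$-affine map $\Lambda:E\to\F_q^k$ and any $b\in\F_q^k$,
\begin{equation}\label{eq:equi}
\#\{t\in T_0:\Lambda(t)=b\}\ge|T_0|\,(q^{-k}-q^{2-e/4}).
\end{equation}
This follows by Kloosterman's fourth moment argument. If $\xi=t_1+t_2$ with $t_i\in T$, then $\bar\xi=\xi/(t_1t_2)$. So $\xi$ is zero or a unit, and in the second case it determines $\{t_1,t_2\}$. The equation $t_1+t_2=t_3+t_4$ thus has at most $3|T_0|^2$ solutions in $T_0$. Since $T_0$ permutes the nontrivial additive characters $\psi$ of $E$ freely,
\[
|T_0|\,\Bigl|\sum_{t\in T_0}\psi(t)\Bigr|^4\le3|E||T_0|^2 .
\]
The mean of $\psi$ on $T_0$ therefore has absolute value at most $q^{2-e/4}$, and Fourier inversion gives \eqref{eq:equi}.

\begin{lemma}\label{lem:glue}
Let $g=a*b$ have rank $s\ge2$, where $a$ or $b$ has rank one. Let $W$ be a Singer subspace with $\dim W\ge30s$. Let $a'\sim a$ and $b'\sim b$ be transversal to $W$, and let $Y\le V$ have dimension at most $2$. Then some $t\in T_0$ satisfies
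\[
ta't^{-1}b'\sim g\qquad\text{and}\qquad tU_{a'}\cap(U_{b'}+Y+W^\perp)=0 .
\]
In particular, $ta't^{-1}b'$ is transversal to $W$.
\end{lemma}

\begin{proof}
Choose bases $(u_i)$ of $U_a$ and $(v_j)$ of $U_b$. Let $(u_i')$ and $(v_j')$ be the bases of $U_{a'}$ and $U_{b'}$ that correspond to them under isometries of Wall forms. By Witt's theorem it suffices to achieve the stated trivial intersection together with
\begin{equation}\label{eq:gram}
(tu_i',v_j')=(u_i,v_j)\quad\text{for all }i,j.
\end{equation}
Let $\pi:V\to W$ be the orthogonal projection. The left side of \eqref{eq:gram} is a constant plus $\Tr_{E/K}(\theta t\,\pi u_i'\,\overline{\pi v_j'})$. Both lists $(\pi u'_i)$ and $(\pi v'_j)$ are independent, and one of them is a single unit of $E$. So the $s-1$ products $\pi u_i'\,\overline{\pi v_j'}$ are independent over $K$. Since $e\ge15s$, \eqref{eq:equi} gives at least $q^{e-2-2s}\ge q^{13s-2}$ solutions of \eqref{eq:gram} in $T_0$.

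If the intersection is nonzero, then $t\pi u=\pi v$ for some $0\ne u\in U_{a'}$ and $v\in U_{b'}+Y$. Each pair $(u,v)$ excludes at most one $t$, and there are at most $q^{2s+4}<q^{13s-2}$ pairs.
\end{proof}

\subsection{Orbit segments}
In this subsection $V$ is symplectic or orthogonal. Conditions on $Q$ are to be ignored in the symplectic case.

\begin{lemma}\label{lem:strings}
Let $x,\hat x\in I$, $e_1,\dots,e_k\in V$ and $L\ge1$, and let $Y\le V$ have dimension at most $4$. Put $N=(k+4)(2L+1)$ and suppose that $D(x)\ge6N$. Then there are $v_1,\dots,v_k$ such that the vectors $x^iv_j$ with $|i|\le L$ are orthogonal to $Y$ and independent modulo $Y$, and
\[
(x^iv_j,v_l)=(\hat x^ie_j,e_l)\quad(|i|\le L),\qquad Q(v_j)=Q(e_j).
\]
\end{lemma}

\begin{proof}
We choose the vectors in turn, keeping the $x^iv_j$ independent modulo $Y'=\sum_{|i|\le L}x^iY$. Let $Z$ be spanned by $Y'$ and the $x^iv_j$ with $j<l$, so that $\dim Z\le N$. The linear conditions on $v_l$ prescribe its inner products with $Z$. They define a nonempty affine subspace $\mathcal A$ of codimension at most $N$.

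If $p\ne0$ is a Laurent polynomial with exponents in $[-L,L]$, then the linear map $p(x)$ has image of dimension at least $D(x)-2L\ge5N$. The remaining conditions prescribe $Q(v)$ and $(x^iv,v)$ for $1\le i\le L$. A nontrivial combination of these quadratic forms has polarization $(p(x)v,v')$, where $p=\beta_0+\sum\beta_i(X^i+\epsilon X^{-i})\ne0$. On the direction space of $\mathcal A$ this has rank at least $3N$. By the Gauss sum bound, the conditions hold on a proportion at least $q^{-N}-q^{-3N/2}$ of $\mathcal A$.

On the other hand, the $v\in\mathcal A$ with $p(x)v\in Z$ for some nonzero $p$ form a proportion at most $q^{N}q^Nq^{-4N}=q^{-2N}$. This is smaller, so $v_l$ exists.
\end{proof}

\begin{corollary}\label{cor:alt}
Suppose that $V$ is orthogonal or $q$ is even. Let $\dim Y\le4$, $k\ge1$ and $D(x)\ge30(k+4)$. Then for some $h\in G$ the element $a=[x,h]$ is alternating of rank $2k$, with $U_a\perp Y$ and $U_a\cap Y=0$.
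\end{corollary}

\begin{proof}
For a totally singular plane $\langle u,v\rangle$, let $\rho_{u,v}\in G$ be the map $\xi\mapsto\xi+(\xi,u)v-(\xi,v)u$. It is alternating of rank $2$. Apply Lemma~\ref{lem:strings} with $L=2$ and all $e_j=0$. The vectors $v_j,xv_j,x^2v_j$ then form a basis of a totally singular space. For $h=\prod_j\rho_{xv_j,x^2v_j}$ we get $[x,h]=\prod_j\rho_{xv_j,\,v_j+x^2v_j}$.
\end{proof}

\section{Regular classes}

\begin{proposition}\label{prop:regular}
There is an absolute constant $c_1\ge30$ as follows. Let $g\in I$ have rank $s\ge1$, and let $n\ge c_1s$. Let $x,y$ be regular with $xgG=yG$. Assume that $f_x\ne f_y$ if $s=1$, and that $x$ has even rank if $V$ is orthogonal with $n$ even. Then
\[
x_1^{-1}y\sim g\quad\text{for some }x_1\in x^G.
\]
If $y$ is standard with Singer factor coprime to $f_x$, then $x_1^{-1}y$ can be taken transversal to $W_y$.
\end{proposition}

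\begin{proof}
We use induction on $s$. The case $s=1$ follows from Lemma~\ref{lem:step}, (R2) applied to $y$, and \eqref{eq:trans}. Let $s\ge2$. We may replace $x$ and $y$ by $G$-conjugates at any point. Throughout, $Y$ denotes $W_y^\perp$ for the current $y$ if $y$ is standard, and $0$ otherwise.

\proofpart{Step 1. Targets that are not alternating}
Write $g=a*b$ with $\rk b=1$. Choose a standard $w\in xaG$ whose Singer factor is coprime to $f_xf_y$. By induction we may assume that $a'=x^{-1}w\sim a$ and that $a'$ is transversal to $W_w$. By Lemma~\ref{lem:step} and $C_I(w)G=I$, we may also assume that $b'=w^{-1}y\sim b$. By \eqref{eq:trans}, $b'$ is transversal to $W_w$ and $U_{b'}\cap Y=0$.

Take $t$ from Lemma~\ref{lem:glue}. It commutes with $w$, so
\[
(txt^{-1})^{-1}y=ta't^{-1}b'\sim g,\qquad (tU_{a'}\oplus U_{b'})\cap Y=0 .
\]

\proofpart{Step 2. Alternating targets of rank two}
If $V$ is symplectic and $q$ is odd, then $Y=0$ and (C4) covers alternating targets of every rank. So assume from now on that $V$ is orthogonal or $q$ is even.

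Fix a hyperbolic pair $u,u'$ and put $V_0=\langle u,u'\rangle^\perp$. The stabilizer of $u$ in $I$ is $I(V_0)R$, where $R\le G$ consists of the maps
\[
E_{v,\gamma}:\xi\mapsto\xi+(\xi,u)v-(\xi,v)u-\gamma(\xi,u)u\qquad(v\in V_0).
\]
Here $\gamma=Q(v)$ in the orthogonal case, and $\gamma\in K$ is arbitrary in the symplectic case. One has
\begin{equation}\label{eq:E}
E_{v,\gamma}^{-1}E_{v',\gamma'}=E_{v'-v,\ \gamma+\gamma'-(v,v')} .
\end{equation}
Let $\sigma_\kappa$ exchange $u$ and $\kappa u'$ and fix $V_0$ pointwise. The group $R$ is transitive on the singular vectors $\xi$ with $(\xi,u)=1$. So if $(xu,u)=\kappa\ne0$, then $x$ is $R$-conjugate to some $\sigma_\kappa\ell_1E_{v,\gamma}$ with $\ell_1\in I(V_0)$. The compression of this element to $u^\perp$ along $u'$ kills $u$ and equals $\ell_1$ on $V_0$. Cramer's rule now gives
\begin{equation}\label{eq:core}
\Phi_{u,0}=\kappa Xf_{\ell_1}/f_x .
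\end{equation}

Choose a standard $\ell\in I(V_0)$ with $\sigma_1\ell G=xG=yG$ and Singer factor coprime to $f_xf_y$. Then $Xf_\ell/f_x$ is skew and vanishes at infinity. In the orthogonal case with $q$ even, $\ell$ has odd rank, so $(X-1)^2\mid f_\ell$. By Lemma~\ref{lem:realize}, some $I$-conjugate of $x$ has $\Phi_{u,0}=\kappa Xf_\ell/f_x$, where $\kappa=1$ if $n$ is even. By \eqref{eq:core} and (R1), $\ell_1$ is conjugate to $\ell$ in $I(V_0)$. If $n$ is odd, this forces $\sigma_\kappa G=\sigma_1G$. Then $\kappa$ is a square, and rescaling the vector makes $\kappa=1$.

The same argument applies to $y$. Since $C_{I(V_0)}(\ell)G=I$, we may pass to $G$-conjugates and assume that
\[
x=\sigma_1\ell E_{v,\gamma},\qquad y=\sigma_1\ell E_{v',\gamma'} .
\]
Neither $v$ nor $v'$ is orthogonal to $W_\ell$, since the Singer factor of $\ell$ divides neither $f_x$ nor $f_y$. Let $T_0$ belong to $W_\ell$. By \eqref{eq:equi}, more than $q^3$ elements $t\in T_0$ satisfy $(tv,v')=\gamma+\gamma'$. Choose one with $tv\notin v'+Ku+Y$. By \eqref{eq:E},
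\[
(txt^{-1})^{-1}y=E_{v'-tv,0}=\rho_{u,v'-tv},
\]
which is alternating of rank $2$. Also $u\notin Y$, for otherwise the function $Xf_\ell/f_y$, which is $\Phi_{u,0}$ for $y$, would have degree at most $2$. Hence $\langle u,v'-tv\rangle\cap Y=0$.

\proofpart{Step 3. Alternating targets of higher rank}
By Step~2 we may assume that $b=x^{-1}y$ is alternating of rank $2$, with $U_b\cap Y=0$. As $D(x)\ge n-2$, Corollary~\ref{cor:alt} applies with $2k=s-2$ and the subspace $U_b+Y$. Then $g'=(x^h)^{-1}y=[x,h]^{-1}b$ is alternating of rank $s$, and $U_{g'}\cap Y=0$.
\end{proof}

\section{Classes with a minimal polynomial of large degree}

\begin{lemma}\label{lem:ends}
Let $g=r*m*r'$ have rank $s$, where $\rk r=\rk r'=1$. Let $z_1,z_2$ be Singer elements on $W$, with $\dim W\ge c_1s$ and $z_1mG=z_2G$. Assume that $z_1=z_2$ if $m=1$, and that $f_{z_1}\ne f_{z_2}$ if $\rk m=1$. Let $x'\in I(W^\perp)$, let $r_1\sim r$ and $r_2\sim r'$ be transversal to $W$, and put
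\[
w_i=z_i\oplus x',\qquad x_1=w_1r_1^{-1},\qquad x_2=w_2r_2 .
\]
Then $(x_1^h)^{-1}x_2\sim g$ for some $h\in G(W)$.
\end{lemma}

\begin{proof}
We first find $h_1\in G(W)$ such that $a'=(x_1^{h_1})^{-1}w_2$ is conjugate to $rm$ and transversal to $W$. If $m=1$, take $h_1=1$. Otherwise Proposition~\ref{prop:regular} gives $k\in G(W)$ with $m'=w_1^{-1}w_2^k\sim m$. Lemma~\ref{lem:glue} gives $t\in T_0$ such that $(tx_1t^{-1})^{-1}w_2^k=tr_1t^{-1}m'$ is conjugate to $rm$ and transversal to $W$. Conjugating by $k^{-1}$ gives $h_1$.

Now apply Lemma~\ref{lem:glue} to $a'$ and $r_2$, noting that $T_0$ centralizes $w_2$.
\end{proof}

\begin{proposition}\label{prop:long}
There is an absolute constant $c_2$ as follows. If $g\in G$ has rank $s\ge s_0$ and $x\in I$ has $D(x)\ge c_2s$, then $g\in(x^{-1})^Gx^G$.
\end{proposition}

\begin{proof}
The set $(x^{-1})^Gx^G$ is closed under inversion, and $g^I=g^G$. So it suffices to find $h\in G$ with $[x,h]\sim g^{\pm1}$. We may replace $x$ by an orthogonal summand of dimension at least $4s$. If $g$ is alternating and either $V$ is orthogonal or $q$ is even, Corollary~\ref{cor:alt} applies. Five cases remain.

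\proofpart{Case 1. Linear and unitary groups}
Write $g=r*m*r'$. Replace $x$ by a cyclic summand of dimension at least $D(x)/2$. In the unitary case choose it so that some $\zeta$ with $\zeta\bar\zeta=1$ is not an eigenvalue. Take standard elements $w_i=z_i\oplus x'$, where $x'=\zeta$ if $V$ is unitary of even dimension and $W=V$ otherwise. We can choose them so that $w_1\in xrG$, $w_2\in x(r')^{-1}G$, both $f_{w_i}$ are coprime to $f_x$, and $z_1,z_2$ are as in Lemma~\ref{lem:ends}.

Lemma~\ref{lem:step} and \eqref{eq:trans} provide transversal $r_1\sim r$ and $r_2\sim r'$ for which $x_1\sim x\sim x_2$. Conjugating each $r_i$ by an element of $T$, we arrange that $x_i\in x^G$. Lemma~\ref{lem:ends} completes this case.

\proofpart{Case 2. Symplectic groups, $q$ odd, $g$ not alternating}
By Lemma~\ref{lem:triangular}, $g=r*m*r'$, and $m\ne1$ because $s\ge3$. If $x$ has a cyclic summand of dimension at least $D(x)/3$ with no eigenvalue $\pm1$, argue as in Case~1. Otherwise we pass to a summand and change the sign of $x$ if necessary. We may then assume that $x$ is unipotent and indecomposable, with blocks of size $k\ge c_2s/3$. Thus $n=k$ if $k$ is even, and $n=2k$ if $k$ is odd.

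Put $e=\lfloor k/2\rfloor$ and $\nu=x-x^{-1}$, so that $K[x]=K[\nu]$. The form $(\nu^iv,v')$ is alternating for even $i$ and symmetric for odd $i$. Choose $v$ with $(\nu^{2e-1}v,v)\ne0$. Then $v\notin\nu V=U_x$, and $(\nu^iv,v)=0$ for $i\ge2e$. Hence $a\mapsto((X-x)^{-1}xav,v)$ is a bijection from $K[\nu]/(\nu^{2e})$ to the proper fractions with denominator $(X-1)^{2e}$.

Let $z$ be a Singer element in dimension $2e$ and let $c\in K^\times$. As in Lemma~\ref{lem:realize}, the skew function $cf_z/(X-1)^{2e}$ corresponds to an element $a=a^*$. The constant term of $a$, as a polynomial in $\nu$, is $\kappa cf_z(1)$, where $\kappa\ne0$ does not depend on $c$ or $z$. Suppose that
\begin{equation}\label{eq:square}
\kappa cf_z(1)\text{ is a square.}
\end{equation}
Then $a=b^2$ for a unit $b\in K[\nu^2]$, and $u=bv\notin U_x$ realizes this function. By \eqref{eq:det}, $x*r_{u,c}\sim z\oplus x'$, with $x'$ unipotent of dimension $n-2e$.

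The class of $x'$ does not depend on $c$ or $z$. For even $k$ there is nothing to prove. For odd $k$, the element $x*r_{u,c}$ has rank $n-1$, so $x'$ is a single Jordan block of size $k+1$. There are two such symplectic classes, and a similitude with nonsquare multiplier exchanges them. As $\rk x'=k$ is odd, they are distinguished by $\det\omega_{x'}$ modulo squares. Modulo squares we have $\det\omega_z\equiv f_z(1)$, so
\[
\det\omega_{x'}\equiv cf_z(1)\det\omega_x\equiv\kappa\det\omega_x .
\]

Next, $f_z(1)=N_{E/K}(1-z)$ and $(1-z)^{q^e-1}=-z^{-1}$. So $f_z(1)$ is a square exactly when $-z\in T^2$. For each $c$ there are therefore many polynomials $f_z$ satisfying \eqref{eq:square}. Choose $z_1,z_2$ with $f_{z_1}\ne f_{z_2}$ for the parameters $c$ of $r$ and $(r')^{-1}$. By \eqref{eq:trans} we obtain the data of Lemma~\ref{lem:ends} with $x_1,x_2\in x^G$, as required.

\proofpart{Models}
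In the other cases we first solve the problem for a convenient element. A \emph{model} is a triple $(\hat x,h,M)$ with $\hat x\in I$, $h\in G$ and $U_h\le M\le V$ such that:
\begin{itemize}
\item $[\hat x,h]\sim g^{\pm1}$;
\item $M$ contains no nonzero $\hat x$-invariant subspace;
\item $\dim M\le2c_1s$ and $\dim(M+\hat xM)\le\dim M+2$.
\end{itemize}
We claim that the existence of a model suffices. Consider the pencil spanned by $\hat x$ and the inclusion, as maps $M\to M+\hat xM$. All its nonzero members are injective over $\overline{\F}_q$. By Kronecker's classification of pencils, there are at most two vectors $e_j$, and integers $L_j$, such that the $\hat x^ie_j$ with $0\le i<L_j$ form a basis of $M$ and those with $0\le i\le L_j$ form a basis of $M+\hat xM$.

For large $c_2$, Lemma~\ref{lem:strings} and Witt's theorem give an isometry of $V$ taking each of these $\hat x^ie_j$ to $x^iv_j$. After conjugating the model, we may assume that $\hat x=x$ on $M$. Then $\hat x^{-1}x$ fixes $U_h$ pointwise, so it preserves $(U_h,\omega_h)$ and commutes with $h$. Therefore
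\[
[x,h]\sim h^{-1}xhx^{-1}=h^{-1}\hat xh\hat x^{-1}\sim[\hat x,h],
\]
which proves the claim.

For the rest of the proof, fix a Singer subspace $W$ with $c_1s\le\dim W\le2c_1s$. Let $z$ be a Singer element on it, extended by $1$ on $W^\perp$.

\proofpart{Case 3. Orthogonal groups, $g$ not alternating}
Here $s$ is even, and we can write $g=r*m*r'$ with $r\sim r'$. Indeed, for even $q$ all reflections are conjugate, and removing one leaves an element of odd rank, which is not alternating. For odd $q$ use Lemma~\ref{lem:triangular}. Two of the $s$ reflections have the same spinor norm (when $s=2$, because $g\in G$), and we move them to the ends.

Choose a reflection $r_1=r_2\sim r$ whose vector $u$ has nonzero components in both $W$ and $W^\perp$. Put $\hat x=zr_1$. Lemma~\ref{lem:ends}, with $z_1=z_2=z$, gives $h\in G(W)$ with $[\hat x,h]\sim g^{-1}$. If $v$ and $\hat xv$ both lie in $W$, then $v\perp u$ and $\hat xv=zv$. Since $z$ is irreducible on $W$, the triple $(\hat x,h,W)$ is a model.

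\proofpart{Case 4. Symplectic groups, $q$ even}
Proposition~\ref{prop:regular} gives $h\in I(W)$ with $[z,h]\sim g^{-1}$. The equation $h(v)\overline{h(v)}=v\bar v$ in $F$ amounts to $e$ homogeneous quadratic equations in $2e$ variables over $\F_q$. We may take one of them to be its trace. The form $\Tr_{F/K}(v\bar v)$ polarizes to the symplectic form, which $h$ preserves, so that equation is the square of a linear one. The total degree is thus at most $2e-1$, and the Chevalley--Warning theorem gives a solution $v\ne0$.

Now $t=v/h(v)$ lies in $T$, the element $th$ fixes $v$, and $[z,th]=[z,h]$. So $(z,th,W\cap v^\perp)$ is a model.

\proofpart{Case 5. Symplectic groups, $q$ odd, $g$ an involution}
Here $s\ge4$. By (C4) there is $h\in I(W)$ such that $m=[z,h]$ is an involution of rank $s-4$; for $s=4$ take $h=m=1$. Put $Z=W\cap(U_m+hU_m)^\perp$. The symplectic form has rank at least $26s$ on $Z$.

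We claim that there are $u_1,u_2\in Z$ with $(u_1,u_2)=1$ such that $(hu,u)=0$ on their span. These are four quadratic equations on $Z^2$, three of them homogeneous. Expand the density of solutions in additive characters. The terms not involving $(u_1,u_2)=1$ total at least $q^{-7}$, by Warning's second theorem. In every other term, the off-diagonal block of the quadratic form has as its skew part a nonzero multiple of the symplectic form. The quadratic form then has rank at least $13s\ge52$, so these terms total at most $q^{-26}$ in absolute value. This proves the claim.

On $\langle u_1,u_2\rangle$ we have $(hu,u')=\beta(u,u')$ for some $\beta\in K$. Replacing $h$ by $-h$ on $W$ if necessary, we may assume that $\beta\ne1$. Choose independent $v_1,v_2\in W^\perp$ with $(v_1,v_2)=-\beta$, and put $P=\langle u_1+v_1,u_2+v_2\rangle$. The spaces $P$, $U_m$ and $h^{-1}P$ are nondegenerate and pairwise orthogonal. Let $a$ be the involution with $U_a=P$, and put $\hat x=za$. Then $[\hat x,h]=a\,m\,a^h\sim g$. Since $P\cap W=0$ and $P\not\le W^\perp$, the argument of Case~3 shows that $(\hat x,h,W)$ is a model.
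\end{proof}

\section{Completion of the proof}

\subsection{The main theorems}
If $g\in G$ has support less than $n/2$, then $g=\lambda g_0$ for a scalar $\lambda\in I$ and an element $g_0$ with $\rk g_0=\supp g$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $C_1,C_2$ be the images of $(y^{-1})^G$ and $x^G$, and let $g\in G$ be noncentral. The centralizers of $x$ and $y$ have order $q^{O(n)}$, so Lemma~\ref{lem:large} applies if $\supp g\ge n/c_1$.

Otherwise write $g=\lambda g_0$ and apply Proposition~\ref{prop:regular} to the pair $(y,\lambda^{-1}x)$. It gives $g\in(y^{-1})^Gx^G$ unless $\rk g_0=1$ and $f_y=f_{\lambda^{-1}x}$. In that event $\det g_0=1$. This excludes orthogonal groups with $q$ odd. Those with $q$ even are excluded because there $\lambda=1$ and $G$ contains no reflection. So $g_0$ is a transvection, $\lambda\in Z(G)$, and condition (1) holds by (R1) and (R2).

Assume (1), and take $y=x$. The image of a transvection $r$ lies in $C_1C_2$ exactly when $xr'\sim\mu x$ for some $r'\sim r$ and $\mu\in Z(G)$. If (3) fails, this holds by Lemma~\ref{lem:step}. If (3) holds, it means that $f_{xr'}=f_x$. By \eqref{eq:det}, this says that the vector $u$ of $r'$ satisfies $(x^iu,u)=0$ for all $i$. Every isotropic $u$ with $\dim Ku=1$ belongs to some $r'\sim r$. So $r'$ exists exactly when $x$ stabilizes a nonzero totally isotropic subspace, or in the linear case a nonzero proper subspace of $\F_q^n$. That is the negation of (2).
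\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $x\in G$ lift an element of $C$, so that $|C_I(x)|\le q^{\tau n^2+O(n)}$. Lemma~\ref{lem:large} covers all $g$ with $\supp g\ge\min(\delta,1/4)n$. It remains to treat $g$ of rank $s$ with $s_0\le s<n/4$. By Proposition~\ref{prop:long} we may assume that $D(x)<c_2s$.

Let $d$ be the largest dimension of an eigenspace of $x$. By the standard formulae \cite{LSe}, the centralizer of $x$ in the algebraic isometry group has dimension at least $d(d-1)/2$. Its identity component has rank at most $n$, so it has at least $q^{d(d-1)/2-n}$ rational points. Given $\eta>0$, we can therefore choose $\tau$ and $r_0$ so that $d\le\eta n$.

Split off an orthogonal summand $V_1$ of $x$ that has the same minimal polynomial as $x$ and at most two Jordan blocks for each eigenvalue. Repeating this on the complement gives $V=V_1\perp\dots\perp V_l$ with $l\le d$. The degrees $D_j$ of the minimal polynomials on the $V_j$ are nonincreasing, and $D_j\le\dim V_j\le2D_j$. So $V_0=V_1\perp\dots\perp V_j$ has dimension
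\[
n'\ge D_1+\dots+D_j\ge\frac{jn}{2l}\ge\frac j{2\eta}.
\]
The eigenspaces of $x_0=x|_{V_0}$ have dimension at most $2j\le4\eta n'$. Hence $|C_{I(V_0)}(x_0)|\le q^{8\eta (n')^2}$.

Take $j$ minimal with $n'\ge4s$. Then $1/(2\eta)\le n'\le(4+2c_2)s$, and $g$ is $G$-conjugate to an element $g_0\in G(V_0)$ of support $s$. If $\eta$ is small enough, Lemma~\ref{lem:large} applies in $V_0$ with $1/(4+2c_2)$ in place of $\delta$. It gives $g_0=(x_0^{h})^{-1}x_0^{h'}$ with $h,h'\in G(V_0)$. Extending $h$ and $h'$ by the identity on $V_0^\perp$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The square of a real class contains $1$, so the first two assertions of (1) follow from Theorem~\ref{thm:A}. For the count, put $d=\lfloor(n-1)/2\rfloor$ in the orthogonal case and $d=\lfloor n/2\rfloor$ otherwise. Consider
\begin{equation}\label{eq:source}
x=\diag(A,A^{-T},I_{n-2d})\in G,
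\end{equation}
where $A\in\mathrm{GL}_d(q)$ is irreducible, is not similar to $A^{-1}$, and has square determinant. This element is regular semisimple and lies in a proper parabolic subgroup. It is real by (R1) and (R2). For large $d$, at least $q^d/3$ elements of $\F_{q^d}$ are eigenvalues of such an $A$. Each class of $S$ accounts for at most $2d|Z(G)|\le n^2$ of them. This gives the stated number of classes.

In (2), every element of $S$ of support less than $n/4$ has a lift $g\in G$ with $\rk g=\supp g$. So Theorem~\ref{thm:B} applies with $\delta=1/4$. An orthogonal $G$ has no element of rank one.
\end{proof}

\subsection{Exact obstructions}\label{sec:obstructions}
Theorem~\ref{thm:A} shows that transvections cannot be included in Theorem~\ref{thm:B}. The other two restrictions are also necessary.

\proofpart{Scalars outside $G$}
This is a variant of the example for $\mathrm{PSL}_n(8)$ in \cite{She}. Let $\lambda\in I\setminus G$ be a scalar. Take $x$ as in \eqref{eq:source}, but with $k=n-2d$ close to $\eta n$. Its class $C$ in $S$ is real, and $|C|\ge|S|^{1-\tau}$ if $\eta$ is small and $n$ is large.

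Suppose that the image of $\lambda g_0\in G$ lies in $C^2$. Then $\mu g_0=x_1^{-1}x_2$, with $x_i\in x^G$ and a scalar $\mu\ne1$. As $\mu$ is not an eigenvalue of $x_2$, the map $x_2-\mu x_1=\mu x_1(g_0-1)$ is injective on the fixed space of $x_1$. So $\rk g_0\ge k$. Thus $C^2$ misses every such element with $\rk g_0<k$.

\proofpart{Support two in symplectic groups}
Let $q\equiv1\pmod4$ and $4\mid n$, and let $x=J\oplus(-J)\in\mathrm{Sp}_n(q)$ with $J$ regular unipotent. Then $x$ is real, cyclic and conjugate to $-x$. Its class $C$ in $S$ has size $|S|^{1-o(1)}$. Let $g$ be nonscalar on a nondegenerate plane $U$ and trivial on $U^\perp$, with $\operatorname{tr}(g|_U)-2$ a nonsquare. Then $U_g=U$ and $-\det\omega_g$ is a nonsquare. We claim that the image of $g$ is not in $C^2$.

It suffices to show that $y=xg$ is not conjugate to $x$ for any cyclic $x$ with all eigenvalues $\pm1$. Take a counterexample of least dimension. After changing the signs of $x$ and $y$ if necessary, $x$ fixes a vector $v\ne0$. If $v\perp U$, then $Kv$ is the fixed space of both $x$ and $y$. They then induce a smaller counterexample on $v^\perp/Kv$.

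So $U\not\le v^\perp=U_x$. The plane $U$ has at most two $\omega_g$-isotropic lines. Hence we can write $g=r_{u,c}*r_{u',c'}$ with $u\notin U_x$. The element $x*r_{u,c}$ has full rank, so it also equals $y*r_{u',-c'}$. Comparing determinants of Wall forms gives $c\equiv-c'$ modulo squares. Then $-\det\omega_g\equiv-cc'$ is a square, a contradiction.

\end{document}
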